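\documentclass{amsart}
\usepackage{amssymb}

\title{Weak containment and amenability of group actions on $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thm}{Theorem}
\newtheorem*{dfnprop}{Definition/Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\Cay}{\mathcal{C}}
\newcommand{\Cone}{\widehat{\mathcal{C}}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We construct a free minimal action of a finitely generated group on the Cantor set which is not amenable, although its full and reduced crossed products coincide. The same holds for all powers of the action. This answers a problem of C. Anantharaman-Delaroche in the negative for discrete groups, and shows that exactness cannot be removed from either part of a theorem of M. Matsumura. For free-by-amenable groups we show that, on the other hand, no assumption on the $C^\ast$-algebra is needed.
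\end{abstract}

\maketitle

\section{Introduction}

An action of a discrete group $\Gamma$ on a $C^\ast$-algebra $A$ has the \emph{weak containment property} (WCP) if the canonical map $A\rtimes\Gamma\to A\rtimes_r\Gamma$ is injective. Amenable actions have the WCP, and the problem of the converse goes back to Anantharaman-Delaroche's paper of 1987 \cite{AD}. Matsumura \cite{M} proved that an action of an exact group on a unital algebra $A$ is amenable if (i) $A$ is commutative and has the WCP, or (ii) $A$ is nuclear and $A\otimes A^{\rm op}$ has the WCP. This was extended to exact locally compact groups by A. Buss, S. Echterhoff and R. Willett \cite{BEW}, and part (i) was extended to \'etale groupoids which are strongly amenable at infinity by J. Kranz \cite{Kr}.

Very recently J. Deng and G. Tian \cite{DT} and B. Fu, K. Li and J. Zhang \cite{FLZ} showed that the WCP for $A=\ell^\infty\Gamma$ forces $\Gamma$ to be exact, which settles the test case proposed at the end of \cite{M}. One might therefore expect exactness to be superfluous in Matsumura's theorem. Our main theorem shows that it is needed in both (i) and (ii).

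\begin{thmA}
There exist a finitely generated non-exact group $\Gamma$ and a free minimal action of $\Gamma$ on the Cantor set $Z$ such that
\[ C(Z^k)\rtimes\Gamma=C(Z^k)\rtimes_r\Gamma\qquad\text{for every }k\geq1. \]
None of the diagonal actions $\Gamma\curvearrowright Z^k$ is amenable.
\end{thmA}

In particular the full crossed product $C(Z)\rtimes\Gamma$ is simple \cite{AS} and not exact.

The WCP without amenability was known for certain non-minimal \'etale groupoids, by Willett \cite{W2} and by V. Alekseev and M. Finn-Sell \cite{AFS}, and for an action of the connected group $PSL(2,\mathbb C)$ on the compact operators \cite{BEW}. To our knowledge no example was known for a discrete group acting on any $C^\ast$-algebra. Since a minimal groupoid is trivially inner exact, Theorem A also shows that inner exactness cannot replace the hypothesis of Kranz. (The contrary was asserted in the preprint \cite{AD2}; see the later survey \cite{AD3} for cases where it does suffice.)

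In the positive direction, there is a class of exact groups for which part (i) holds for all $C^\ast$-algebras. It contains the countable virtually free groups and the surface groups.

\begin{thmB}
Let $\Gamma$ be a countable group having a free normal subgroup with amenable quotient. Then an action of $\Gamma$ on an arbitrary $C^\ast$-algebra is amenable if and only if it has the WCP.
\end{thmB}

The group of Theorem A is a graphical small cancellation group, and $Z$ is obtained from the horofunctions of a coned-off Cayley graph. The action is amenable in the Borel sense outside a set $W$ of points which are limits of relators. The representations living on $W$ come from an action of a free group, and the relators are designed so that their regular representations approximate all of these.

Several ideas are borrowed. Recovering a full norm from finite covers by property FD is the idea of \cite{W2} and \cite{AFS}. Non-exact groups whose relators are finite covers of labelled graphs are due to G. Arzhantseva and D. Osajda \cite{AO} \cite{Os}, following Gromov. Relators were coned off in \cite{GS}, and our compactification is modelled on the one used by N. Ozawa for relatively hyperbolic groups \cite{Oz}; see also \cite{KOO} for boundary actions of graphical small cancellation groups. The proof of Theorem B combines the multiplicative domain argument of \cite{M} with the Connes--St{\o}rmer transitivity theorem.

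\section{Preliminaries}

We collect here the notation and the known results to be used.

An action on $A$ is amenable if there is a net of finitely supported positive definite functions $h_i$ from $\Gamma$ to the center of $A^{\ast\ast}$ with $h_i(e)\le1$ and $h_i(g)\to1$ ultraweakly for all $g$. A group acting amenably on a compact space is exact. An exact group admits such functions with values in $\ell^\infty\Gamma$ and converging in norm. If it is finitely generated, it has property A: for each $\varepsilon>0$ there are $k$ and nonnegative unit vectors $\zeta_g\in\ell^2\Gamma$, supported in the $k$-ball around $g$, with $\langle\zeta_g,\zeta_{g'}\rangle\geq1-\varepsilon$ for adjacent $g,g'$. See \cite{AD} and \cite[Chapters 4 and 5]{BO}.

Let a countable group $\Gamma$ act on a compact metrizable space $X$. Each $\xi\in X$ gives a representation $\lambda_\xi$ of $C(X)\rtimes_r\Gamma$ on $\ell^2\Gamma$ by
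\[ \lambda_\xi(u_hf)\delta_g=f(g^{-1}\xi)\delta_{gh^{-1}}. \]
Given a covariant representation $(\pi,u)$ on $H$, we extend $\pi$ to bounded Borel functions, and we also write $\pi$ for the integrated form.

\begin{dfnprop}
An invariant Borel set $E\subseteq X$ is Borel amenable if there are Borel maps $\nu_N:E\to{\rm Prob}(\Gamma)$ with $\|g\nu_N(\xi)-\nu_N(g\xi)\|_1\to0$ for all $g$ and $\xi$. In this case the restriction of any covariant representation to $\pi(1_E)H$ factors through $C(X)\rtimes_r\Gamma$.
\end{dfnprop}

Indeed, the maps $V_N\zeta=\sum_g\delta_g\otimes\pi(\nu_N(\cdot)(g)^{1/2})\zeta$ are isometries on $\pi(1_E)H$, and $V_N^\ast(\lambda_h\otimes\pi(f)u_h)V_N\to\pi(f)u_h$ strongly there by bounded convergence.

Borel amenability passes to finite unions and to preimages under equivariant Borel maps. It holds if a nonempty finite subset of $\Gamma$ can be assigned to each $\xi\in E$ in an equivariant Borel way. It also holds if there are Borel maps $g_j:E\to\Gamma$ such that the sequences $(g\,g_j(\xi))_j$ and $(g_j(g\xi))_j$ always have a common tail, up to a shift: take $\nu_N(\xi)=\frac1N\sum_{j\le N}\delta_{g_j(\xi)}$. Here the sequence may also depend on a point of a probability measure preserving $\Gamma$-space, over which one then integrates.

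The next ingredient is property FD of free groups.

\begin{thm}[\cite{LSh}]
For a finitely generated free group $F$, the representations $\ell^2(F/N)$, where $N$ runs over the normal subgroups of finite index, are jointly faithful on $C^\ast(F)$.
\end{thm}

If $P$ is a finite $F$-set, then $C(P)\rtimes F$ embeds canonically into $B(\ell^2P)\otimes C^\ast(F)$. Hence the norm of an element of $C(P)\rtimes F$ is the limit of its norms on $\ell^2(P\times F/N)$, which increase as $N$ decreases.

We also need operator norm localization for a tree.

\begin{thm}[\cite{CTWY}]
For every $k$ and $\varepsilon>0$ there is $k'$ with the following property. If $Q$ is a bounded operator of propagation at most $k$ on the $\ell^2$-space of the $4$-regular tree, then $\|Q\zeta\|\geq(1-\varepsilon)\|Q\|$ for some unit vector $\zeta$ whose support has diameter at most $k'$.
\end{thm}

Lastly, let $\Theta$ be a graph whose edges are oriented and labelled by a finite set $S$. Assume that the labelling is reduced, that is, reduced paths (paths without backtracking) have freely reduced labels. A \emph{piece} is a reduced path whose label is also read on a path which is not its image under a label-preserving automorphism of $\Theta$. The condition $Gr'(1/6)$ requires every piece contained in a simple closed path $\gamma$ to be shorter than $|\gamma|/6$. The group defined by $\Theta$ is generated by $S$, with the labels of closed paths as relations.

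\begin{thm}[\cite{Gr}\cite{GS}]
Let $\Theta$ satisfy $Gr'(1/6)$ and let $\Cay$ be the Cayley graph of the group it defines.
\begin{itemize}
\item[{\rm (i)}] Every label-preserving map from a component of $\Theta$ to $\Cay$ is an isometric embedding with convex image.
\item[{\rm (ii)}] Every nonempty cyclically reduced closed path in $\Cay$ has a cyclic subpath which lies in such an image and is completed to a simple closed path of this image by at most three pieces.
\end{itemize}
\end{thm}

Part (i) is \cite[Lemma 2.15]{GS}. Part (ii) is Greendlinger's lemma \cite[Section V.4]{LS}, applied to the diagrams given by \cite[Lemma 2.13]{Gr}.

\section{Construction of the group}

The relators will be made from finite subsets of an algebraic action of a free group. Give $\mathbb F_3((t^{-1}))^2$ the maximum norm, with $|t|=3$. Let
\[ M=\mathbb F_3((t^{-1}))^2/\mathbb F_3[t]^2, \]
identified with $\{v:|v|<1\}$, and let $\mu$ be the Haar probability measure of this totally disconnected compact group. The free group $F$ on two letters $h_1,h_2$ acts on $(M,\mu)$ by
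\[ h_1=\begin{pmatrix}t&1\\1&0\end{pmatrix},\qquad
h_2=\begin{pmatrix}1&1\\1&-1\end{pmatrix}h_1\begin{pmatrix}1&1\\1&-1\end{pmatrix}^{-1}. \]
Put $\Sigma=\{h_1^{\pm1},h_2^{\pm1}\}$. The finite sets $P_m=t^{-m}\mathbb F_3[t]^2/\mathbb F_3[t]^2$ are $F$-invariant. The average of a locally constant function over $P_m$ equals its integral for all large $m$.

Let $[z]\in\mathbb F_3^2$ be the coefficient of $t^{-1}$ in $z\in M$. We regard $M$ as a graph, with an edge from $z$ to $h_iz$ labelled $([z],h_i,[h_iz])$ for $i=1,2$. This is a reduced labelling by a finite set $S$. A reduced word $w=s_k\cdots s_1$ determines the path $z,s_1z,\dots,wz$, whose label we denote by $c(w,z)$. For $L\subseteq M$, let $L^w$ be the set of $z$ for which this path lies in $L$.

\begin{lem}\label{expansive}
If two reduced paths of length $2k$ in $M$ have the same label, then their midpoints $z,z'$ satisfy $|z-z'|\le3^{-k}$. Only countably many points of $M$ have a nontrivial stabilizer.
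\end{lem}

\begin{proof}
The four matrices in $\Sigma$ have degree one in $t$, and the kernels of their leading coefficients are the four lines of $\mathbb F_3^2$. So for $v\neq0$ we have $|sv|=3|v|$ for all but one $s\in\Sigma$. The differences of corresponding vertices of the two paths have norm at most $1/9$, so they are related by these matrices without reduction modulo $\mathbb F_3[t]^2$. If $z\ne z'$, the norm is tripled by the first step in at least one of the two directions. It is then tripled by each further step, since the exceptional letter is the one leading back. This proves the first claim. It follows that a nontrivial cyclically reduced word has finitely many fixed points, which gives the second.
\end{proof}

Let $B_0\subseteq C(M)\rtimes F$ be the countable set of finite sums $a=\sum u_wf_w$ with locally constant $\mathbb Q(i)$-valued coefficients. For a closed set $L\subseteq M$, let $\mathcal S(L)$ be the compact convex set of states $\varphi$ on $C(M)\rtimes F$ such that $\varphi(u_wf)=0$ whenever $f$ vanishes on $L^w$.

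For a finite set $Y_n\subseteq M$, regarded as an induced subgraph, and a normal subgroup $N_n\subseteq F$ of finite index, we consider the covering graph $\widetilde Y_n=Y_n\times F/N_n$, in which $s\in\Sigma$ leads from $(z,q)$ to $(sz,sq)$. Each $a\in B_0$ defines an operator on $\ell^2\widetilde Y_n$ by
\[ a^{(n)}\delta_{(z,q)}=\sum_{w\,:\,z\in Y_n^w}f_w(z)\delta_{(wz,wq)}. \]
The following lemma is the analytic core of the construction.

\begin{lem}\label{choice}
There are clopen sets $M=K_1\supseteq K_2\supseteq\cdots$, integers $m_n$ and normal subgroups $N_n^0\subseteq F$ of finite index such that $Y_n=K_n\cap P_{m_n}$ and $K=\bigcap K_n$ satisfy the following conditions.
\begin{itemize}
\item[{\rm (i)}] $Y_n\cap K_{n+1}=\emptyset$, $|Y_n|\geq\frac{19}{20}|P_{m_n}|$, and all points of $K$ have trivial stabilizer.
\item[{\rm (ii)}] For any finite index normal subgroups $N_n$ of $F$ contained in $N_n^0$,
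\[ \re\varphi(a)\le\limsup_n\|a^{(n)}\|\qquad(a\in B_0,\ \varphi\in\mathcal S(K)). \]
\end{itemize}
\end{lem}

\begin{proof}
List $B_0$ as $a_1,a_2,\dots$, with each element repeated infinitely often. Suppose that $L=K_n$ has been chosen. Write $a=a_n=\sum u_wf_w$, $a^L=\sum u_wf_w1_{L^w}$ and $\varepsilon=2^{-n}/50$, and put
\[ \beta=\limsup_m\|a^L\|_{C(P_m)\rtimes F},\qquad
\mathcal T=\{\varphi\in\mathcal S(L):\re\varphi(a)\geq\beta+1/n\}. \]
We claim that there is a clopen set $U$ with $\mu(U)\le\varepsilon$ such that $\varphi(1_U)>0$ for all $\varphi\in\mathcal T$.

Suppose not. For a locally constant $f\geq0$, the set $U=\{f>\mu(f)/\varepsilon\}$ has measure at most $\varepsilon$, so some $\varphi\in\mathcal T$ satisfies $\varphi(f)\le\mu(f)/\varepsilon$. One $\varphi$ can be chosen for finitely many functions $f_1,\dots,f_k$ at once. Otherwise the compact convex set $\{(\varphi(f_i)-\mu(f_i)/\varepsilon)_i:\varphi\in\mathcal T\}$ could be strictly separated from $(-\infty,0]^k$, and a nonnegative combination of the $f_i$ would give a contradiction. By compactness there is $\varphi\in\mathcal T$ with $\varphi|_{C(M)}\le\mu/\varepsilon$.

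Since $\mu$ is invariant, the spectral measure of the GNS representation of $\varphi$ is absolutely continuous with respect to $\mu$. After adding infinitely many copies of $L^2(M,\mu)$, we can realize $\varphi$ by a unit vector $\eta\in L^2(M,\mu;\ell^2)$, where $C(M)$ acts by multiplication and
\[ (u_{h_i}\zeta)(h_iz)=V_i(z)\zeta(z) \]
for measurable maps $V_1,V_2:M\to U(\ell^2)$. As $F$ is free, any two such maps define a covariant representation. Approximate $V_1,V_2$ in measure, for the strong topology, by locally constant maps, and approximate $\eta$ by locally constant unit vectors. We obtain states $\varphi'$ with $\varphi'(a^L)$ arbitrarily close to $\varphi(a^L)=\varphi(a)$. Now $\varphi'(a^L)$ and $\varphi'(1)$ are integrals of locally constant functions, so they do not change when $\mu$ is replaced by the uniform measure on $P_m$ with $m$ large. Hence $|\varphi'(a^L)|\le\beta$. This contradicts $\varphi\in\mathcal T$ and proves the claim.

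Choose $m_n$ with $|Y_n|=\mu(K_n)|P_{m_n}|$ and $\|a^L\|_{C(P_{m_n})\rtimes F}>\beta-1/n$. The element $a^L$ acts on $\ell^2(P_{m_n}\times F/N_n)$ as $a^{(n)}\oplus0$. So property FD gives $N_n^0$ such that $\|a^{(n)}\|>\beta-1/n$ whenever $N_n\subseteq N_n^0$. Let $U'$ be a clopen set of measure at most $\varepsilon$ containing $Y_n$ and the $n$-th point with nontrivial stabilizer, and put $K_{n+1}=K_n\setminus(U\cup U')$. Then (i) holds. A state $\varphi\in\mathcal S(K)$ belongs to $\mathcal S(L)$ and vanishes on $1_U$, so it is not in $\mathcal T$. Thus $\re\varphi(a_n)\le\|a_n^{(n)}\|+2/n$, which gives (ii).
\end{proof}

The shape of $Y_n$ near a vertex $z$ need not converge when $n\to\infty$ and $z$ converges. We remedy this by attaching finite trees. Put $\kappa_n(z)=2^{-j}$, where $j\le n$ is maximal with $z\in K_j$. For each reduced path $y=(z_0,\dots,z_k)$ in $M$ with $k\geq1$, $z_0\in Y_n$, $z_1\notin Y_n$ and
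\[ \theta(y):=\kappa_n(z_1)+\dots+\kappa_n(z_k)<1, \]
add to $Y_n$ a new vertex $y$ and put $z(y)=z_k$. Join $y$ to its \emph{parent} $(z_0,\dots,z_{k-1})$ by a copy of the last edge of the path. We call the resulting graph $Y_n^+$, its subgraph $Y_n$ the \emph{core}, and the added trees \emph{hairs}. On the core we put $\theta=0$ and $z(y)=y$. The labelling of $Y_n^+$ is reduced, the degrees are at most $4$, and the hairs have depth less than $2^n$.

\begin{lem}\label{pieces}
There are integers $p_1<p_2<\cdots$ such that the label of a reduced path of length $p_n$ in $Y_n^+$ is read on no other path of $\bigsqcup_mY_m^+$.
\end{lem}

\begin{proof}
Fix $n$, and consider long reduced paths in $Y_n^+$ and $Y_m^+$ with the same label. All but the first and last $2^n$ vertices of the first path lie in the core. If $m\le n$, the same is true of the second. By Lemma \ref{expansive} the two midpoints are then very close points of the finite set $Y_1\sqcup\dots\sqcup Y_n$. So they are equal, and so are the paths.

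Let $m>n$. The set $Y_n$ is at positive distance from $K_{n+1}$. By Lemma \ref{expansive}, all vertices $y$ of the second path satisfy $z(y)\notin K_{n+1}$, except for a number at each end which depends only on $n$. These vertices lie in a hair and have $\kappa_m(z(y))\geq2^{-n}$. Since $\theta<1$, there are fewer than $2^{n+1}$ of them. This bounds the length independently of $m$.
\end{proof}

Put
\[ \ell_n=2p_n,\qquad q_n=6(2\ell_n+2)p_n,\qquad r_n=n|Y_n|4^{q_n+1}. \]
Choose $N_n\subseteq N_n^0$ with no nontrivial element of length less than $r_n$. The covering graph $\widetilde Y_n^+=Y_n^+\times F/N_n$ has girth at least $r_n$, and its deck group $F/N_n$ is transitive on the fibers. By Lemma \ref{pieces}, the pieces of $\Theta=\bigsqcup\widetilde Y_n^+$ lying in $\widetilde Y_n^+$ are shorter than $p_n$. So $\Theta$ satisfies $Gr'(1/6)$.

Let $\Gamma$ be the group defined by $\Theta$, and let $\Cay$ be its Cayley graph, with metric $d$ and with $\Gamma$ acting on the left. We now regard $c(w,z)$ as an element of $\Gamma$. A \emph{relator of level $n$} is the image $R\subseteq\Cay$ of a component of $\widetilde Y_n^+$ under a label-preserving map, together with its projection to $Y_n^+$. Through this projection we speak of the core of $R$ and of the functions $z$ and $\theta$ on $R$. A relator is determined by one of its vertices and the projection of that vertex. Hence each vertex lies in finitely many relators of each level, and
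\begin{equation}\label{overlap}
\text{a relator of level $n$ shares no reduced path of length $p_n$ with another relator.}
\end{equation}

The next lemma is the usual obstruction coming from large girth (cf. \cite{W1}).

\begin{lem}\label{nonexact}
Each $\widetilde Y_n$ has a component of average degree at least $3.6$, and $\Gamma$ is not exact.
\end{lem}

\begin{proof}
The graph $Y_n$ has at least $(2-\frac4{20})|P_{m_n}|$ edges, which gives the first claim. Embed such a component $C$ in $\Cay$. Suppose that $\zeta_g$ are vectors as in property A, with $\varepsilon=0.01$. For large $n$ and every $h\in\Gamma$, the function $g\mapsto\zeta_g(h)$ on $C$ is supported on a forest, whose adjacency matrix has norm at most $2\sqrt3$. Summing over $h$ gives $0.99\cdot3.6\,|C|\le2\sqrt3\,|C|$, which is false.
\end{proof}

\section{Construction of the action}

For each relator $R$ of level $n$, add to $\Cay$ a \emph{cone vertex} $v_R$, joined to every vertex of $R$ by an edge of length $\ell_n$. Denote the resulting graph by $\Cone$ and its metric by $\hat d$. Its balls are finite because $\ell_n\to\infty$.

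A \emph{lift} of a path in $\Cone$ is obtained by replacing each passage $(g,v_R,g')$ with a $d$-geodesic from $g$ to $g'$, which lies in $R$ by convexity. We call these geodesics \emph{cone syllables}. Together with the remaining edges of the path, they are the \emph{syllables} of the lift.

\begin{lem}\label{polygon}
Consider a closed path in $\Cone$ which consists of at most six geodesics and visits no cone vertex twice. Then each of its lifts is null-homotopic in the graph $\Cay$. If the path contains $(g,v_R,g')$ with $R$ of level $n$, then $d(g,g')\le q_n$.
\end{lem}

\begin{proof}
Let $R$ be any relator, of level $n$, and let $\sigma_R$ be the syllable of $v_R$, empty if $v_R$ is not visited. On one of the geodesics, take the first and the last syllable containing an edge of $R$. The part of the geodesic between them has length at most $2\ell_n$, since otherwise there is a shortcut through $v_R$. So at most $6(2\ell_n+2)$ syllables contain an edge of $R$. By convexity and \eqref{overlap}, each of them other than $\sigma_R$ contains at most $p_n$ such edges. Thus, outside $\sigma_R$, the lift traverses edges of $R$ at most $q_n$ times. If the lift is null-homotopic, each edge of $\sigma_R$ is traversed again, so the second claim follows from the first.

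Suppose that the cyclic reduction of the lift is nonempty. By Greendlinger's lemma it has a subpath $\tau$ in some relator $R$, of level $n$, with $|\tau|\geq r_n-3p_n$ and with endpoints at distance at most $3p_n$. What remains of $\sigma_R$ after the reduction is a geodesic $\sigma$, and $\tau$ has at most $q_n$ edges outside $\sigma$. If the part of $\tau$ in $\sigma$ is one segment or is empty, its length is at most $q_n+3p_n$. Otherwise $\tau$ contains the whole complement of $\sigma$, and then $|\sigma|\le q_n$. In both cases $|\tau|\le2q_n+3p_n$, contrary to the choice of $r_n$.
\end{proof}

From now on we choose the $d$-geodesics in the lifts equivariantly. Let $\gamma$ be a geodesic of $\Cone$ starting in $\Gamma$. A cone syllable of level $n$ in its lift has length at least $2\ell_n=4p_n$. An edge of $\gamma$ next to the syllable of $v_R$ does not lie in $R$, as $\gamma$ is geodesic. Hence cancellation occurs only between two cone syllables, and by \eqref{overlap} a syllable of level $n$ loses fewer than $p_n$ edges at each end. If $\gamma$ ends at a cone vertex and is prolonged by an arbitrary edge, the same holds for all syllables but the last.

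For $\gamma$ infinite or ending in $\Gamma$, let $\bar\gamma$ be its reduced lift, with the last $p_n$ edges removed if $\gamma$ ends with a cone syllable of level $n$. Then $\bar\gamma$ is an initial segment of the reduced lift of any geodesic, or prolonged geodesic, extending $\gamma$.

\begin{lem}\label{tripod}
Let $\gamma,\gamma'$ be geodesics of $\Cone$ from $g,g'\in\Gamma$ to $x\in\Gamma$.
\begin{itemize}
\item[{\rm (i)}] Let $\alpha,\alpha'$ be initial segments of $\gamma,\gamma'$ ending in $\Gamma$. Let $\sigma$ be a simple path from $g$ to $g'$, made of at most three geodesics, whose lift has length $k\le\min(|\bar\alpha|,|\bar\alpha'|)$. Assume that no cone vertex of $\sigma$ lies on $\gamma\cup\gamma'$, none of $\alpha$ on $\gamma'$, and none of $\alpha'$ on $\gamma$. Then, after deleting at most $k$ initial edges from each of $\bar\alpha$ and $\bar\alpha'$, one is an initial segment of the other.
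\item[{\rm (ii)}] There is $n_0$, depending only on $g$ and $g'$, such that if the first edges of $\gamma,\gamma'$ lead to cone vertices $v_R,v_{R'}$ of levels at least $n_0$, then $R=R'$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Cut $\gamma$ and $\gamma'$ at their first common cone vertex, if there is one, and apply Lemma \ref{polygon} to the closed path which they form with $\sigma$. It shows that, in the universal covering tree of $\Cay$, the paths $\bar\alpha$ and $\bar\alpha'$ are initial segments of two geodesics with a common endpoint, whose starting points are at distance at most $k$.

(ii) Fix a geodesic $\sigma$ from $g$ to $g'$. Its lift has length $k\geq\hat d(g,g')$. Take $n_0$ with $p_{n_0}>k$, and suppose that $R\neq R'$ have levels $n,n'\geq n_0$. The cone vertices of $\gamma$ and $\gamma'$ are too far from $g$ and $g'$, respectively, to lie on $\sigma$. Moreover $v_R\notin\gamma'$, because $\hat d(g',v_R)\le k+\ell_n<2\ell_{n'}+\ell_n$. Likewise $v_{R'}\notin\gamma$. Apply (i) to the first syllables. If $n\le n'$, say, then $R$ and $R'$ share a reduced path of length $3p_n-k>p_n$, contrary to \eqref{overlap}.
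\end{proof}

Next we describe limits of relators. Let $D$ be the product of $M$ with the one-point compactification $(\mathbb N\times\Sigma)\cup\{\infty\}$, and let $D_\ast=D\sqcup\{\ast\}$. A relator $R$ defines $\omega_R\in D_\ast^\Gamma$ as follows. We put $\omega_R(g)=\ast$ outside $R$ and $\omega_R(g)=(z(g),\infty)$ on the core. On the hairs we put $\omega_R(g)=(z(g),(j,s))$, where $2^{-j}\le\theta(g)<2^{1-j}$ and $s$ is the letter leading to the parent.

Let $\Omega$ be the set of limits $\omega=\lim\omega_{R_i}$, with levels tending to infinity, whose \emph{support} $T=\{g:\omega(g)\ne\ast\}$ is nonempty. The support is the pointwise limit of the $R_i$, so it spans a convex subtree of $\Cay$.

\begin{lem}\label{limits}
Let $\omega\in\Omega$ and $\omega(e)=(z,\infty)$. Then $z\in K$, and $\omega$ is determined by $z$. Moreover $\omega(g)\in M\times\{\infty\}$ if and only if $g=c(w,z)$ for some $w$ with $z\in K^w$. Such a $w$ is unique, its length is $d(e,g)$, and $\omega(g)=(wz,\infty)$.
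\end{lem}

\begin{proof}
Let $n_i$ be the level of $R_i$ and let $y_i\in Y_{n_i}^+$ be the projection of $e$. Then $z(y_i)\to z$ and $\theta(y_i)\to0$. The function $\kappa=\lim\kappa_n$ vanishes exactly on $K$. If $z_i\to z'$, then $\kappa_{n_i}(z_i)\to\kappa(z')$, with eventual equality if $z'\notin K$. Since $\kappa_n(z(y))\le\max(\theta(y),2^{-n})$ on $Y_n^+$, we have $z\in K$.

For a reduced word $w=s_k\cdots s_1$, put $\theta_z(w)=\sum_{j=1}^k\kappa(s_j\cdots s_1z)$. Follow $w$ from $y_i$, ignoring for the moment the restriction $\theta<1$ on the hairs. The path first moves towards the core or inside it, and then moves away from it. Along the first part $\theta\le\theta(y_i)$, so both $\theta$ and $\kappa_{n_i}$ tend to $0$ there. Along the second part $\theta$ increases by the values of $\kappa_{n_i}$. Hence the value of $\theta$ at the endpoint tends to $\theta_z(w)$ and is eventually at least $\theta_z(w)$.

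So, for large $i$, the path exists in $Y_{n_i}^+$ if and only if $\theta_z(w)<1$, and its label is then $c(w,z)$. In this case $\omega(c(w,z))$ equals $(wz,\infty)$ if $\theta_z(w)=0$, and equals $(wz,(j,s_k^{-1}))$ if $2^{-j}\le\theta_z(w)<2^{1-j}$. These paths are exactly the reduced paths from $e$ in the convex tree $T$, and all claims follow.
\end{proof}

Let $b$ be a function on the vertices of $\Cone$, considered modulo constants. An edge from $v$ to $v'$ is \emph{descending} for $b$ if its length is $b(v)-b(v')$. Define $\psi_b\in D_\ast^\Gamma$ by $\psi_b(g)=\omega_R(g)$ if there is exactly one descending edge at $g$ and it leads to $v_R$, and by $\psi_b(g)=\ast$ otherwise. For $x\in\Gamma$ put
\[ b_x=\hat d(\cdot,x),\qquad\xi_x=(b_x,\psi_{b_x}). \]
Let $X$ be the closure of $\{\xi_x\}$ for pointwise convergence, with the normalization $b(e)=0$. It is a totally disconnected compact metrizable $\Gamma$-space.

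For $\omega\in\Omega$ with support $T$, put $\xi_\omega=(b,\psi)$, where $b=\hat d(\cdot,T)$, $\psi=\omega$ on $T$, and $\psi=\psi_b$ outside $T$. Note that $\omega$ can be recovered from $\xi_\omega$.

\begin{lem}\label{points}
\begin{itemize}
\item[{\rm (i)}] Let $\omega_{R_i}\to\omega\in\Omega$, with levels tending to infinity, and let $x_i\in\Gamma$. Assume that, for each vertex $v$ and all large $i$, some geodesic from $v$ to $x_i$ passes through $v_{R_i}$. Then $\xi_{x_i}\to\xi_\omega$.
\item[{\rm (ii)}] Let $\xi=(b,\psi)\in X$ be different from all $\xi_x$. Then $b$ is constant on its sinks, that is, on the vertices without a descending edge. If $b$ is bounded below, then $\xi=\xi_\omega$ for some $\omega\in\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Since balls are finite, the assumption gives $b_{x_i}\to b=\hat d(\cdot,T)$ modulo constants. It also shows that the edge from any $g'\in T$ to $v_{R_i}$ is eventually descending for $b_{x_i}$. Fix $g\in\Gamma$. By Lemma \ref{tripod}(ii), for large $i$ each descending edge for $b_{x_i}$ at $g$ leads to $v_{R_i}$ or belongs to a fixed finite set. If $g\in T$, then $b$ is minimal at $g$, so the edge to $v_{R_i}$ is eventually the only one. If $g\notin T$, the descending edges at $g$ are eventually those for $b$. In both cases $\psi_{b_{x_i}}(g)$ has the required limit.

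(ii) Write $\xi=\lim\xi_{x_i}$, where $x_i$ leaves every finite set. At a sink $v$, the first edges of geodesics to $x_i$ leave every finite set. So $v\in\Gamma$, and these edges lead to cone vertices $v_{R_i}$ with levels tending to infinity. By Lemma \ref{tripod}(ii), the $R_i$ are eventually the same for any two sinks, so $b$ takes the same value at both. If $b$ is bounded below, every vertex is joined to a sink by a descending path, which is eventually descending for $b_{x_i}$. Now (i) applies to a subsequence along which $\omega_{R_i}$ converges.
\end{proof}

Fix a minimal nonempty closed invariant subset $X'\subseteq X$, and put
\[ Z_0=\{(b,\psi)\in X':b\text{ is minimal at }e,\ \psi(e)\in M\times\{\infty\}\},\qquad W=\Gamma Z_0. \]
The set $Z_0$ is compact. It contains no $\xi_x$, because $\psi_{b_x}(x)=\ast$. By Lemmata \ref{limits} and \ref{points}, the first coordinate of $\psi(e)$ maps $Z_0$ homeomorphically onto a closed set $K'\subseteq K$. Let $\iota:K'\to Z_0$ be the inverse. For $z\in K'$, Lemma \ref{limits} gives
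\begin{equation}\label{return}
\begin{gathered}
g^{-1}\iota(z)\in Z_0\iff g=c(w,z)\text{ for some $w$ with }z\in K^w;\\
\text{then $w$ is unique, }\ |w|=d(e,g)\ \text{ and }\ g^{-1}\iota(z)=\iota(wz).
\end{gathered}
\end{equation}

\begin{lem}\label{amenable}
The sets $X'\setminus W$ and $\{(\xi,\xi')\in W\times W:\xi\ne\xi'\}$ are Borel amenable.
\end{lem}

\begin{proof}
We divide each set into invariant Borel parts and use the criteria of Section 2. All choices below are Borel when starting points are selected by a fixed enumeration of $\Gamma$.

To a point $\xi_x$ we assign $\{x\}$. If $\xi_\omega\in X'\setminus W$, then $\omega$ specifies a parent in $T$ for every vertex of $T$. Of two adjacent vertices exactly one is the parent of the other. So following parents gives rays, any two of which have a common tail.

It remains, for the first set, to treat $\xi=(b,\psi)=\lim\xi_{x_i}$ with $b$ unbounded below. Give the edges of $\Cone$ independent uniform random weights in $[0,1]$. By Lemma \ref{tripod}(ii), each vertex has finitely many descending edges. Start at an element of $\Gamma$ where $b$ is smaller than at all sinks, and always follow the descending edge of least weight. This gives a geodesic ray $\gamma$. It suffices to show that $\bar\gamma$ and $\bar\gamma'$ have a common tail for any two such rays, taken with the same weights.

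If the rays meet, they coincide from then on. Suppose that they are disjoint. Take a geodesic joining them which meets them only at its endpoints. If an endpoint is a cone vertex, add the next edge of its ray. After discarding initial parts of the rays, we have a simple path $\sigma$, made of at most three geodesics, which joins their starting points in $\Gamma$ and meets them nowhere else. Let $\alpha,\alpha'$ be long initial segments of the rays, ending in $\Gamma$. Take still longer ones, ending where $b$ is smaller than on all of $\sigma\cup\alpha\cup\alpha'$. For large $i$ the latter extend to geodesics ending at $x_i$, and the added parts miss $\sigma\cup\alpha\cup\alpha'$ because $b_{x_i}$ decreases along them. So Lemma \ref{tripod}(i) applies to $\alpha$ and $\alpha'$, with $k$ independent of their lengths. This gives the common tail.

Now let $\xi\neq\xi'$ be in $W$. Put $T_0=\{g:g^{-1}\xi\in Z_0\}$ and define $T_0'$ likewise. By \eqref{return} these are connected subsets of the supports, hence convex subtrees of $\Cay$. Suppose that they meet. If the tree $T_0\cap T_0'$ contained a bi-infinite reduced path through some $g$, then Lemma \ref{expansive} would give $\iota^{-1}(g^{-1}\xi)=\iota^{-1}(g^{-1}\xi')$, which is impossible. So this tree is finite or has exactly one end, and one of the criteria applies.

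Finally suppose that $r=\hat d(T_0,T_0')>0$. We show that the set of points of $T_0$ at distance $r$ from $T_0'$ is finite. Otherwise there are geodesics of length $r$ from $g_1,g_2\in T_0$ to $g_1',g_2'\in T_0'$, with $g_1$ and $g_2$ arbitrarily far apart. These geodesics are then disjoint, and the lengths of their lifts are bounded in terms of $r$. Choose relators $R\ni g_1,g_2$ and $R'\ni g_1',g_2'$ of different large levels, and close up the two geodesics through $v_R$ and $v_{R'}$. By Lemma \ref{polygon} the lift is null-homotopic, so every edge of the segment $[g_1,g_2]\subseteq T_0$ is traversed again. Some such edge must lie in $[g_1',g_2']\subseteq T_0'$, a contradiction.
\end{proof}

The next lemma says that every orbit looks like $Z_0$ along most of a large relator.

\begin{lem}\label{good}
Let $\xi\in X'$. In each relator of level $n$ one can declare at most $4^{q_n+1}$ vertices bad, so that the following holds. If $g_i$ is a vertex of the core of $R_i$ which is not bad, the levels tend to infinity and $z(g_i)\to z$, then $z\in K'$ and $g_i^{-1}\xi\to\iota(z)$.
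\end{lem}

\begin{proof}
Fix a metric on $X$. Given $R$ of level $n$, choose $x_R\in\Gamma$ such that $g^{-1}\xi_{x_R}$ is within $1/n$ of $g^{-1}\xi$ for all $g\in R$. Call $g\in R$ bad if, for some vertex $v$ with $\hat d(g,v)<\ell_n$, some geodesic from $v$ to $x_R$ avoids $v_R$. Two bad vertices are joined by a chain of four geodesics avoiding $v_R$, and hence by a simple path of at most four geodesics avoiding $v_R$. Closing it up through $v_R$, we see from Lemma \ref{polygon} that their $d$-distance is at most $q_n$. This gives the bound on their number.

Along a subsequence, $g_i^{-1}\omega_{R_i}$ converges to some $\omega$ with $\omega(e)=(z,\infty)$. Lemma \ref{points}(i), applied to $g_i^{-1}R_i$ and $g_i^{-1}x_{R_i}$, gives $g_i^{-1}\xi\to\xi_\omega$. So $\xi_\omega\in Z_0$ and $\xi_\omega=\iota(z)$. The limit does not depend on the subsequence.
\end{proof}

By Lemma \ref{nonexact}, each level has a core containing a cycle, and so with at least $r_n$ vertices. Hence $Z_0$ is nonempty. By \eqref{return} and Lemma \ref{choice}(i), $\Gamma$ acts freely on $W$. We now make the action free everywhere without changing $W$.

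\begin{lem}\label{free}
There are a free minimal action of $\Gamma$ on the Cantor set $Z$ and an equivariant continuous surjection $Z\to X'$ whose fibers over $W$ are singletons.
\end{lem}

\begin{proof}
For $g\ne e$, partition the open set $\{\xi\in X':g\xi\ne\xi\}$ into clopen sets $U_1,U_2,\dots$ with $gU_j\cap U_j=\emptyset$. Successively give each $\xi\in U_j$ the least color in $\{0,1,2\}$ not already given to $g\xi$ or $g^{-1}\xi$. This defines a locally constant function $\chi_g$ with $\chi_g(g\xi)\ne\chi_g(\xi)$. Let $Z$ be the closure of
\[ \{(\xi,(\chi_g(h^{-1}\xi))_{g,h}):\xi\in W\}\subseteq X'\times\{0,1,2\}^{(\Gamma\setminus\{e\})\times\Gamma}, \]
where $\Gamma$ shifts the index $h$. The coordinates $(g,e)$ and $(g,g^{-1})$ differ on $Z$, so the action is free. The fibers over $W$ are singletons, since each $\chi_g(h^{-1}\,\cdot)$ is continuous on a neighborhood of $W$. A nonempty closed invariant subset of $Z$ maps onto $X'$, so it contains these fibers and equals $Z$. Being infinite, minimal, metrizable and totally disconnected, $Z$ is a Cantor set.
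\end{proof}

We identify $Z_0$ and $W$ with their preimages in $Z$. A sequence in $Z$ converges to a point of $W$ as soon as its image in $X'$ does. Thus $\iota$ remains continuous, and Lemmata \ref{amenable} and \ref{good} hold with $Z$ in place of $X'$.

\section{Proof of the main theorem}

We are ready to prove Theorem A, in the following form.

\begin{thm}
For the action $\Gamma\curvearrowright Z$ constructed above and every $k\geq1$, the action $\Gamma\curvearrowright C(Z^k)$ has the WCP and is not amenable.
\end{thm}

\begin{proof}
The actions are not amenable since $\Gamma$ is not exact. By Lemma \ref{amenable}, the complement of the diagonal in $Z^k$ is Borel amenable. A covariant representation concentrated on the diagonal factors through $C(Z)\rtimes\Gamma$. So it suffices to prove the WCP for $Z$.

Let $(\pi,u)$ be a covariant representation on $H$, and let $J$ be the kernel of the map $C(Z)\rtimes\Gamma\to C(Z)\rtimes_r\Gamma$. By Lemma \ref{amenable}, $J$ annihilates $\pi(1_{Z\setminus W})H$. The space $\pi(1_W)H$ is spanned by the translates of $H_0=\pi(1_{Z_0})H$. It is therefore enough to prove
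\begin{equation}\label{goal}
\re\langle\pi(\tilde a)\eta,\eta\rangle\le\|\tilde a\|_r
\end{equation}
for all unit vectors $\eta\in H_0$ and all finite sums $\tilde a=\sum u_g\tilde f_g$ with locally constant $\mathbb Q(i)$-valued coefficients. Indeed, \eqref{goal} then extends by density to the full crossed product, and shows that $J$ annihilates $H_0$.

First we turn $\eta$ into a state in $\mathcal S(K)$. Let $\pi_0$ be the representation of the bounded Borel functions of $M$ on $H_0$ obtained by restricting them to $K'\cong Z_0$. For $w\in F$ put
\[ v_w=\sum_{g\in\Gamma}u_g\pi_0(1_{E(w,g)}),\qquad E(w,g)=\{z\in K^w:c(w,z)=g^{-1}\}. \]
The sum is finite. By \eqref{return}, $v_w$ is a partial isometry on $H_0$ with $v_w\pi_0(f)=\pi_0(f\circ w^{-1})v_w$. Moreover $v_e=1$, $v_{w^{-1}}=v_w^\ast$, and $v_{w'w}=v_{w'}v_w$ if the word $w'w$ is reduced.

Such a function on a free group is positive definite (cf. \cite{Bo}). To see this, consider the form $\sum\langle v_{w'^{-1}w}\zeta_w,\zeta_{w'}\rangle$ over a finite set of words closed under taking prefixes, and let $w=w_0s$ be a longest word. Deleting $w$ and replacing $\zeta_{w_0}$ by $\zeta_{w_0}+v_s\zeta_w$ decreases the form by $\|\zeta_w\|^2-\|v_s\zeta_w\|^2\geq0$. So the form is nonnegative by induction. It follows that
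\[ \varphi(u_wf)=\langle v_w\pi_0(f)\eta,\eta\rangle \]
defines a state on $C(M)\rtimes F$, and clearly $\varphi\in\mathcal S(K)$.

Let $r$ be such that $\tilde f_g=0$ for $d(e,g)>r$. Extend each $\tilde f_g\circ\iota$ to a locally constant $\mathbb Q(i)$-valued function $f_g'$ on $M$, with $f'_g=0$ if $\tilde f_g=0$. Define
\[ a=\sum_{|w|\le r}u_wf_w\in B_0,\qquad f_w(z)=f'_{c(w,z)^{-1}}(z). \]
By \eqref{return}, $\langle\pi(\tilde a)\eta,\eta\rangle=\varphi(a)$. We may assume that $\re\varphi(a)>0$. Choose clopen sets $V_j\subseteq M$ decreasing to $K'$, so that $\varphi(a1_{V_j})=\varphi(a)$. By Lemma \ref{choice}(ii), there are $n_j\to\infty$ and components $C_j$ of $\widetilde Y_{n_j}$ such that the restriction $Q_j$ of $a^{(n_j)}$ to $\ell^2C_j$ satisfies
\begin{equation}\label{lower}
\|Q_j\|\geq\|Q_j1_{V_j}\|\geq\re\varphi(a)-1/j.
\end{equation}
Here $1_{V_j}$ acts on $\ell^2C_j$ through the function $z$.

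Identify $C_j$ with the core of a relator, and assume $r_{n_j}>2r$. Two vertices $g,g'\in C_j$ with $d(g,g')\le r$ are joined by exactly one reduced path of length at most $r$ in $C_j$. So the $(g',g)$ entry of $Q_j$ is $f'_{g'^{-1}g}(z(g))$. The corresponding entry of $\lambda_\xi(\tilde a)$ is $\tilde f_{g'^{-1}g}(g^{-1}\xi)$. Hence the compression of $Q_j$ to a subset $E\subseteq C_j$ has norm at most $\|\tilde a\|_r$, provided that some $\xi\in Z$ satisfies
\begin{equation}\label{match}
\tilde f_h(g^{-1}\xi)=f_h'(z(g))\qquad(g\in E,\ h\in\Gamma).
\end{equation}
After passing to a subsequence, we are in one of two cases.

\begin{itemize}
\item[(i)] Assume that every $C_j$ contains a cycle. Fix any $\xi\in Z$, and let $B_j\subseteq C_j$ be the set of bad vertices. By Lemma \ref{good} and the compactness of $M$, \eqref{match} holds for $E=C_j\setminus B_j$ when $j$ is large. The stabilizer $G_j$ of $C_j$ in the deck group commutes with $Q_j$, and acts freely on $C_j$ with at most $|Y_{n_j}|$ orbits. Since $|C_j|\geq r_{n_j}$, we have $|G_j|\geq n_j|B_j|$. Take unit vectors with $\langle Q_j\zeta,\zeta'\rangle=\|Q_j\|$. The average of $\|1_{B_j}h\zeta\|^2+\|1_{B_j}h\zeta'\|^2$ over $h\in G_j$ is at most $2|B_j|/|G_j|\le2/n_j$. So the compression of $Q_j$ to $E$ has norm at least $(1-o(1))\|Q_j\|$, and \eqref{lower} gives \eqref{goal}.

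\item[(ii)] Assume that every $C_j$ is a tree, and let $0<\varepsilon<1$. By operator norm localization, there are unit vectors $\zeta_j$ with supports of uniformly bounded diameter and $\|Q_j1_{V_j}\zeta_j\|\geq(1-\varepsilon)\|Q_j1_{V_j}\|$. For large $j$ the support contains a vertex $y_j$ with $z(y_j)\in V_j$. We may assume that $z(y_j)\to z\in K'$, and we place $C_j$ in $\Cay$ so that $y_j=e$. For each $w$, if $z(y_j)\in Y_{n_j}^w$ for infinitely many $j$, then $z\in K^w$. So by \eqref{return}, \eqref{match} holds for large $j$ with $\xi=\iota(z)$ and with $E$ the ball of any fixed radius around $y_j$ in $C_j$. For a suitable radius this ball supports both $\zeta_j$ and $Q_j1_{V_j}\zeta_j$. Now \eqref{lower} gives $(1-\varepsilon)\re\varphi(a)\le\|\tilde a\|_r$, and \eqref{goal} follows.\qedhere
\end{itemize}
\end{proof}

\section{Proof of the second theorem}

We turn to Theorem B. The notation of Sections 3--5 is no longer in force. The Connes--St{\o}rmer theorem \cite{CS} says that any two normal states on a type ${\rm III}_1$ factor with separable predual are approximately unitarily equivalent in norm. Let $\mathcal Q$ be a von Neumann algebra with separable predual which is a direct integral of such factors. By disintegration, the same conclusion holds for any two normal states on $\mathcal Q$ which agree on its center.

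\begin{proof}[Proof of Theorem B]
Let $\Lambda\subseteq\Gamma$ be the free normal subgroup, and assume that $\Gamma\curvearrowright A$ has the WCP. The group $\Gamma$ is exact, being an extension of exact groups \cite{KW}. So it suffices to find an equivariant unital completely positive (ucp) map from $\ell^\infty\Gamma$ to the center of $A^{\ast\ast}$, and to compose it with the positive definite functions given by exactness.

We first reduce to the separable case. The full norm of an element of $A\rtimes_{\rm alg}\Gamma$ is the infimum of its full norms over the separable invariant subalgebras containing its coefficients. By the usual iteration, $A$ is a directed union of separable invariant subalgebras $B$ with the WCP. A cluster point of equivariant ucp maps into the centers of the $B^{\ast\ast}\subseteq A^{\ast\ast}$ is a map of the required kind. So let $A$ be separable. Then $A^{\ast\ast}$ is a product of algebras $\mathcal N=A^{\ast\ast}p$ with separable predual, where $p$ is an invariant central projection. We treat one such $\mathcal N$, with center $C$.

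Represent $\mathcal N$ in standard form on $H$, with the action implemented by $u$ \cite{Ha}. Let $\mathcal R\subseteq B(H')$ be the Araki--Woods factor of type ${\rm III}_1$ in standard form. The algebra $\mathcal Q=\mathcal N'\,\bar\otimes\,\mathcal R$ is a direct integral of type ${\rm III}_1$ factors. It has center $C$ and carries the action $\beta_g={\rm Ad}(u_g\otimes1)$. Fix a normal conditional expectation $E:\mathcal Q\to C$, a faithful normal state $\nu$ on $C$, and $\varepsilon>0$. For each free generator $s$ of $\Lambda$, the states $\nu\beta_s^{-1}E$ and $\nu E\beta_s^{-1}$ agree on $C$. So there is a unitary $w_s\in\mathcal Q$ such that $\beta_s'={\rm Ad}(w_s(u_s\otimes1))$ satisfies
\begin{equation}\label{almost}
\|\nu\beta_s^{-1}E\beta_s'-\nu E\|<\varepsilon\quad\text{on }\mathcal Q.
\end{equation}

Since $\Lambda$ is free, $a\mapsto ap\otimes1$ and $s\mapsto w_s(u_s\otimes1)$ define a nondegenerate covariant representation of $(A,\Lambda)$. The WCP passes to $\Lambda$ because $A\rtimes\Lambda\subseteq A\rtimes\Gamma$. So we get a representation of $A\rtimes_r\Lambda$, which extends to $\tilde A\rtimes_r\Lambda$, where $\tilde A$ is the unitization. As in \cite{M}, extend it by Arveson's theorem to a ucp map on $(\ell^\infty\Gamma\otimes\tilde A)\rtimes_r\Lambda$. Both $A$ and $\Lambda$ lie in the multiplicative domain. Hence restriction gives a ucp map $\ell^\infty\Gamma\to\mathcal N'\,\bar\otimes\,B(H')$ which is $\Lambda$-equivariant for $\beta'$.

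Averaging over the unitary groups of increasing finite-dimensional subalgebras generating $\mathcal R'$, and taking a cluster point, gives a conditional expectation of $\mathcal N'\,\bar\otimes\,B(H')$ onto $\mathcal Q$. It commutes with ${\rm Ad}(u_s\otimes1)$ and with ${\rm Ad}(w_s)$, and hence with $\beta'$. Composing with this expectation and then with $E$, we obtain a ucp map $\Phi_\varepsilon:\ell^\infty\Gamma\to C$. The maps $\beta_s^{-1}E\beta_s'$ and $E$ are $C$-linear, so \eqref{almost} gives
\[ |\nu(c\,\beta_s^{-1}\Phi_\varepsilon(sf))-\nu(c\,\Phi_\varepsilon(f))|\le\varepsilon\|c\|\|f\|\qquad(c\in C,\ f\in\ell^\infty\Gamma). \]
Thus a point-ultraweak cluster point $\Phi$ of the $\Phi_\varepsilon$, as $\varepsilon\to0$, is $\Lambda$-equivariant. The element $\beta_g\Phi(g^{-1}f)$ depends only on $g\Lambda$. Its average with respect to an invariant mean on $\Gamma/\Lambda$ defines the desired $\Gamma$-equivariant ucp map. The converse implication is proved in \cite{AD}.
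\end{proof}

One case of the problem for discrete groups is left open: we do not know whether Theorem B holds for every exact group.

\end{document}
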